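\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Mc}{\mathscr{M}}
\newcommand{\ddc}{{\rm dd}^c}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\SPer}{{\rm SPer}}

\title[Speed of equidistribution for H\'enon maps]{Speed of equidistribution of periodic points for H\'enon maps in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
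Let $f$ be a H\'enon map of $\C^2$, or more generally a regular automorphism of $\C^k$, of entropy $\log d$. We prove that its saddle points of period $n$ equidistribute towards the equilibrium measure with speed $d^{-n/k+o(n)}$ on $\Cc^2$ test functions, and that at most $d^{n-n/k+o(n)}$ fixed points of $f^n$ are not saddles. For $k=2$ and points of least period $n$, the exponent is optimal for every map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every polynomial automorphism of $\C^2$ with positive entropy is conjugate to a H\'enon map \cite{FM}. The regular automorphisms of Sibony \cite{Sib} extend this class to $\C^k$. Such a map $f$ has entropy $\log d$ for an integer $d\geq2$, which is its degree when $k=2$, and $f^n$ has $d^n$ fixed points. These points equidistribute towards the equilibrium measure, as shown by Bedford--Lyubich--Smillie \cite{BLS} for $k=2$ and by Dinh--Sibony \cite{DS} for all $k$. Recently, de Th\'elin--Dinh--Kaufmann \cite{DDK2} obtained an exponential speed for $k=2$. Their rate is not explicit, and the one given by their proof depends on the size of $Df$ and on the H\"older exponents of the Green functions. To our knowledge, no speed was known for $k\geq3$.

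We obtain here an explicit rate, which is valid in every dimension and depends only on $d$ and $k$. The complete statement is Theorem \ref{thm:main}.

\begin{theorem*}
Let $f$ be a regular automorphism of $\C^k$ with entropy $\log d$ and equilibrium measure $\mu$. Let $P_n$ be the set of all fixed points of $f^n$, or of the saddle ones, or of the saddle points of least period $n$. Then there are constants $A$ and $A_\beta$ such that
$$\Big|\Big\langle \frac1{d^n}\sum_{a\in P_n}\delta_a-\mu,\phi\Big\rangle\Big|\leq
\begin{cases}
A\,e^{A\sqrt{n\log n}}\,d^{-n/k}\,\|\phi\|_{\Cc^2},\\[2pt]
A_\beta\, n^{\beta/2}\,d^{-\beta n/(2k)}\,\|\phi\|_{\Cc^\beta}\quad\text{for }0<\beta<2.
\end{cases}$$
Moreover, at most $Ae^{A\sqrt{n\log n}}d^{n-n/k}$ fixed points of $f^n$ are not saddles.
\end{theorem*}

\textbf{Sharpness.} For every H\'enon map of $\C^2$, the exponent in $d^{-n/2}$ is optimal for the saddle points of least period $n$, because of the points of period $n/2$. We do not know whether the subexponential factor can be removed, and we do not claim optimality in the other cases. However, for even $k$ and $0<\beta\leq2$, no exponent larger than twice ours can hold for all maps, whichever points are used. See Proposition \ref{prop:sharp}.

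\medskip

\textbf{Earlier work and method.} Exponential equidistribution for endomorphisms of $\P^k$ was proved in \cite{DDK1}. For explicit rates in dimension one, see \cite{FRL,GV,Oku}. Luo--Zhou \cite{LZ1,LZ2} obtained equidistribution, with no speed, for H\'enon-like maps and for automorphisms of compact K\"ahler manifolds with simple action on cohomology.

Our proof does not use Pesin theory, laminarity or mixing. As in \cite{Din,DS}, we split $f^n$ into a forward and a backward part, and we view the periodic points as the zeros of $\Phi=f^{n_+}-f^{-n_-}$. One integration by parts shows that the preimages under $\Phi$ of an exponentially small sphere are equidistributed at the required speed. It remains to see that most of them are close to saddle points. The obstacle, already identified in \cite{DS}, comes from near tangencies between the graph of $f^n$ and the diagonal.

The main new ingredient is Proposition \ref{prop:key}, which bounds the mass of the non-hyperbolic orbit segments. It is proved by iterating the Chern--Levine--Nirenberg inequality, localized by a function of the derivatives of the iterates. The metrics involved are those of Gromov \cite{Gro}. The induction over blocks of time is inspired by Yomdin's theory \cite{Yom} and by its applications to the tangent dynamics \cite{Bur,BCS}. Hyperbolicity is then deduced by Lewowicz's method of quadratic forms \cite{Lew}.

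\medskip

\textbf{Convention.} The letter $C$ stands for positive constants that may differ at each occurrence. They depend on $f$ and on a radius $R$, but never on $n$, $n_\pm$, $B$ or $\Lambda$. We write $z_i:=f^i(z)$. Balls are closed, and $\B(R)$ is the one of radius $R$ centered at $0$.

\section{Green functions and the equilibrium measure}

Let $f$ be a polynomial automorphism of $\C^k$, $k\geq 2$, and let $d_\pm\geq2$ be the degrees of $f^{\pm1}$. We assume that $f$ is \emph{regular}: the indeterminacy sets $I^\pm$ of $f^{\pm1}$ in $\P^k$ are disjoint. We normalize $\ddc$ so that $(\ddc\log^+\|z\|)^k$ has mass one. We will use the following results of Sibony \cite[Chapter 2]{Sib}.

\begin{enumerate}
\item[(F1)] There is an integer $1\leq p\leq k-1$ such that $d:=d_+^p=d_-^{k-p}$. For $f^{-1}$, the corresponding integer is $k-p$.
\item[(F2)] The Green functions $G^\pm:=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|$ are continuous and psh. They satisfy $G^\pm\circ f^{\pm1}=d_\pm G^\pm$ and $G^\pm\leq\log^+\|z\|+C$. The function $G^\pm-\log\|z\|$ is bounded near each point at infinity that is not in $I^\pm$.
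\item[(F3)] The currents $(\ddc G^+)^p$ and $(\ddc G^-)^{k-p}$ are supported by $\{G^+=0\}$ and $\{G^-=0\}$ respectively. Their product $\mu$ is a probability measure, the equilibrium measure.
\item[(F4)] The map $f^n$ has exactly $d^n$ fixed points in $\C^k$, counted with multiplicity.
\end{enumerate}

Set $G:=\max(G^+,G^-)$. By (F2), the function $G-\log^+\|z\|$ is bounded. For $l,m\geq0$ we define
\begin{equation}\label{eq:H}
H_{l,m}:=\max(d_+^mG^+,d_-^lG^-)=\max_{-l\leq i\leq m}G\circ f^i .
\end{equation}

Products of currents are taken in the sense of Bedford--Taylor, see \cite[Chapter III]{Dem}. Our basic tool is the following version of the Chern--Levine--Nirenberg inequality.

\begin{lemma}\label{lem:CLN}
Let $u,\tau,\tau'$ be continuous psh functions on $\C^k$ and $\rho:=\tau-\tau'$. Let $s\in\mathbb R$ and $\delta>0$. Assume that $\{\rho\leq s+\delta\}$ is compact and that $0\leq u\leq M$ on this set. Then, for every positive closed current $T$ of bi-dimension $(q,q)$,
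$$\int_{\{\rho\leq s\}}(\ddc u)^q\wedge T\leq\Big(\frac{qM}{\delta}\Big)^q\int_{\{\rho\leq s+\delta\}}(\ddc\tau)^q\wedge T.$$
\end{lemma}

\begin{proof}
Suppose first that $q=1$. The function $\chi:=(s+\delta-\rho)^+=\max(\tau,\tau'+s+\delta)-\tau$ is supported by $\{\rho\leq s+\delta\}$ and satisfies $\ddc\chi\wedge T\geq-\ddc\tau\wedge T$. Hence
$$\delta\int_{\{\rho\leq s\}}\ddc u\wedge T\leq\int\chi\,\ddc u\wedge T=\int(u-M)\,\ddc\chi\wedge T\leq M\int_{\{\rho\leq s+\delta\}}\ddc\tau\wedge T.$$
In general, apply this $q$ times with $\delta/q$ in place of $\delta$.
\end{proof}

Identities of the next type are classical, compare \cite{Blo}.

\begin{lemma}\label{lem:MA}
We have $(\ddc H_{l,m})^k=d^{l+m}\mu$.
\end{lemma}

\begin{proof}
Set $u:=d_+^mG^+$, $v:=d_-^lG^-$, $X:=\ddc u$, $Y:=\ddc v$ and $W:=\ddc\max(u,v)$. For $\eta>0$, the functions $(v-u-\eta)^+$ and $(u-v)^+$ have disjoint supports. Letting $\eta\to0$, we see that the product of $(W-X)\wedge(W-Y)$ with any monomial in $X,Y,W$ vanishes. In particular $(W^p-X^p)\wedge(W^{k-p}-Y^{k-p})=0$, that is,
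$$W^k=X^p\wedge W^{k-p}+W^p\wedge Y^{k-p}-X^p\wedge Y^{k-p}.$$
By (F3), $\max(u,v)$ equals $v$ on the support of $X^p$ and equals $u$ on that of $Y^{k-p}$. So each of the three products on the right is equal to $X^p\wedge Y^{k-p}=d^{l+m}\mu$.
\end{proof}

\begin{lemma}\label{lem:Phi}
If $l+m\geq1$, then $\big|\log^+\|f^m-f^{-l}\|-H_{l,m}\big|\leq C$ on $\C^k$, with $C$ independent of $l$ and $m$.
\end{lemma}

\begin{proof}
Set $w:=z_{-l}$, $w':=z_m$ and $N:=\max(\|w\|,\|w'\|)$. Since $H_{l,m}(z)=\max(G(w),G(w'))$, the difference $H_{l,m}(z)-\log^+N$ is uniformly bounded. Also $\|w-w'\|\leq2N$. So it suffices to find $\eta>0$, independent of $z,l,m$, such that $\|w-w'\|\geq\eta N$ whenever $N\geq1/\eta$.

If there is none, we get a sequence along which $N\to\infty$, $\|w-w'\|=o(N)$, and $w,w'$ converge to the same point at infinity. If this point is not in $I^+$, then $G^+(w)$ and $G^+(w')$ are both $\log N+O(1)$. This contradicts $G^+(w')=d_+^{l+m}G^+(w)$. Otherwise the point is not in $I^-$, and we argue in the same way with $G^-$.
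\end{proof}

\section{Dynamical metrics}\label{sec:metrics}

In this section we fix $R\geq1$, $B\geq2$ and integers $n_\pm\geq1$ with $n:=n_-+n_+\geq5$. We identify real $(1,1)$-forms with Hermitian forms, so that $\omega:=\ddc\|z\|^2$ corresponds to $v\mapsto\|v\|^2$. Set $\omega_i:=(f^i)^*\omega$ and
$$\Omega^-:=\sum_{i=-n_-}^{0}\omega_i,\qquad\Omega^+:=\sum_{i=0}^{n_+}\omega_i,\qquad\Omega:=\sum_{i=-n_-}^{n_+}\omega_i .$$
Let $\kappa_1\geq\cdots\geq\kappa_k$ be the eigenvalues of $\Omega^+$ with respect to $\Omega^-$. Along a hyperbolic orbit, one expects the first $p$ of them to be large and the others to be small.

\begin{definition}
Let $V(R):=\{z:\|z_i\|\leq R\text{ for }-n_-\leq i\leq n_+\}$. The \emph{exceptional set} is $\Ec:=\Ec^+\cup\Ec^-$, where
$$\Ec^+:=V(R)\cap\{\kappa_p\leq B\}\quad\text{and}\quad\Ec^-:=V(R)\cap\{\kappa_{p+1}\geq1/B\}.$$
\end{definition}

\begin{proposition}\label{prop:key}
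Let $u$ be a continuous psh function on $\C^k$ with $0\leq u\leq M$ on $V(3R)$. Then
$$\int_{\Ec^\pm}(\ddc u)^k\leq M^kB^Ce^{C\sqrt{n\log n}}\,d^n\,d_\pm^{-n_\pm}.$$
\end{proposition}

Replacing $f$ by $f^{-1}$ and exchanging $n_+$ with $n_-$ turns $\Ec^-$ into $\Ec^+$, so we only treat $\Ec^+$. We will add the forward iterates little by little. For $0\leq j\leq n_+$, define
$$\Omega_j:=\sum_{i=-n_-}^{j}\omega_i,\qquad g_j(z):=\log\Big(1+\sum_{i=-n_-}^{j}\Big\|\frac{z_i}{2R}\Big\|^{2n}\Big),$$
$$J_j:=\log\frac{\Omega_j^k}{\omega^k},\qquad J'_j:=\log\frac{\Omega_j^{p-1}\wedge\Omega_0^{k-p+1}}{\omega^k},\qquad\psi_j:=J_j-J'_j.$$
Thus $\Omega_0=\Omega^-$ and $\Omega_{n_+}=\Omega$. Let $\lambda_{j,1}\geq\cdots\geq\lambda_{j,k}\geq1$ be the eigenvalues of $\Omega_j$ with respect to $\Omega_0$. These objects have the following properties, where $0\leq j\leq j+\ell\leq n_+$.

\begin{enumerate}
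\item[(P1)] The $g_j$ are smooth non-negative psh exhaustion functions that increase with $j$, and $g_{n_+}\leq1$ on $V(R)$. On $\{g_j\leq4\}$, the points $z_{-n_-},\ldots,z_j$ lie in $\B(3R)$ and $\ddc g_j\leq Cn^2\Omega_j$.
\item[(P2)] On $\{g_j\leq4\}$ we have $g_{j+\ell}\leq Cn\,d_+^\ell$.
\item[(P3)] The functions $J_j$ and $J'_j$ are smooth, non-negative and psh. On $\{g_{j+\ell}\leq4\}$ we have $J_{j+\ell}\leq Cn$ and $\Omega_{j+\ell}\leq e^{C\ell}\Omega_j$.
\item[(P4)] We have $0=\psi_0\leq\psi_1\leq\cdots\leq\psi_{n_+}$ and $\lambda_{j,p}\leq e^{\psi_j}\leq(2\lambda_{j,p})^k$.
\item[(P5)] For $p\leq h\leq k$, the form $ke^{\psi_j}\Omega_j^{h-1}\wedge\Omega_0-\Omega_j^h$ is strongly positive.
\end{enumerate}

\subsection{Position of the orbit -- Properties (P1) and (P2)}

The function $g_j$ is the logarithm of a sum of squared moduli of holomorphic functions, so it is psh. On $V(R)$ it is at most $\log(1+(n+1)4^{-n})\leq1$. If $g_j(z)\leq4$, then $\|z_i\|\leq2Re^{2/n}\leq3R$ for $-n_-\leq i\leq j$. The bound on $\ddc g_j$ follows from the inequalities $\ddc\log(1+S)\leq\ddc S$, for $S\geq0$ smooth and psh, and $\ddc\|w\|^{2n}\leq n^2\|w\|^{2n-2}\ddc\|w\|^2$. This gives (P1).

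If $g_j(z)\leq4$ and $0\leq i\leq\ell$, then $\log^+\|z_{j+i}\|\leq d_+^iG(z_j)+C\leq Cd_+^\ell$. This gives (P2).

\subsection{Growth of the derivatives -- Properties (P3) to (P5)}

The quotient by $\omega^k$ of a product of $k$ forms $\omega_i$ is a sum of squared moduli of Jacobian determinants. Since $\Omega_j\geq\Omega_0\geq\omega$, the functions $J_j$ and $J_j'$ are therefore smooth, psh and non-negative. On $\{g_{j+\ell}\leq4\}$ the orbit segment lies in $\B(3R)$, where $Df^{\pm1}$ is bounded. So $C^{-1}\omega_i\leq\omega_{i+1}\leq C\omega_i$ for $-n_-\leq i<j+\ell$, and (P3) follows.

At a given point, write $\Omega_0=\sum e_i$ and $\Omega_j=\sum\lambda_{j,i}e_i$ in a basis that diagonalizes both forms. For $I\subset\{1,\ldots,k\}$, let $\lambda_I:=\prod_{i\in I}\lambda_{j,i}$ and $e_I:=\bigwedge_{i\in I}e_i$. Then
$$e^{-\psi_j}=\binom{k}{p-1}^{-1}\sum_{|I|=k-p+1}\lambda_I^{-1}.$$
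Each $\lambda_{j,i}$ increases with $j$ by the min-max principle, and so does $\psi_j$. Every $I$ in the sum contains an index $\leq p$, so $\lambda_I\geq\lambda_{j,p}$. For $I=\{p,\ldots,k\}$ we have $\lambda_I\leq\lambda_{j,p}^k$. This proves (P4).

Finally,
$$\Omega_j^h=h!\sum_{|I|=h}\lambda_Ie_I\quad\text{and}\quad\Omega_j^{h-1}\wedge\Omega_0=(h-1)!\sum_{|I|=h}\sum_{i\in I}\lambda_{I\setminus\{i\}}e_I.$$
If $|I|\geq p$, the largest element $i$ of $I$ is at least $p$. Hence $\lambda_I\leq\lambda_{j,p}\lambda_{I\setminus\{i\}}\leq e^{\psi_j}\lambda_{I\setminus\{i\}}$, which gives (P5).

\subsection{Induction over blocks of time}

Let $\varepsilon:=1/(k\log(4B))\leq 1$ and set
$$\rho_j:=g_j+\varepsilon\psi_j,\qquad\tau_j:=g_j+\varepsilon J_j .$$
Then $\rho_j=\tau_j-\varepsilon J_j'$ and $\rho_j\geq g_j$, so Lemma \ref{lem:CLN} applies to the pair $(\rho_j,\tau_j)$. For $0\leq q\leq k$ and $3\leq s\leq4$, consider the masses
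$$\Mc_j(q,s):=\int_{\{\rho_j\leq s\}}(\ddc\tau_j)^q\wedge\Omega_0^{k-q},$$
and put $\Mc_j(-1,s):=0$.

\begin{lemma}\label{lem:base}
We have $\Mc_0(q,s)\leq n^Cd^{n_-}$.
\end{lemma}

\begin{proof}
Let $u:=\tau_0+\sum_{i=-n_-}^0\|z_i\|^2$, so that $\Mc_0(q,s)\leq\int_{\{g_0\leq4\}}(\ddc u)^k$. By (P1) and \eqref{eq:H}, the set $\{g_0\leq4\}$ is contained in $\{H_{n_-,0}\leq c\}$ for a constant $c$. On $\{H_{n_-,0}\leq c+1\}$, the points $z_{-n_-},\ldots,z_0$ lie in a fixed ball, so $0\leq u\leq Cn$ there. We conclude by Lemma \ref{lem:CLN} with $\rho=\tau=H_{n_-,0}$ and by Lemma \ref{lem:MA}.
\end{proof}

The next lemma is the heart of the proof. Over a block of length $\ell$, either the mass grows like $d_+^{(p-1)\ell}$ instead of $d_+^{p\ell}$, or the index $q$ drops. The second alternative is expensive, but it can occur only $k$ times.

\begin{lemma}\label{lem:step}
Let $0\leq j<j+\ell\leq n_+$ and $3\leq s\leq4-1/n$. Then
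$$\Mc_{j+\ell}(q,s)\leq n^Cd_+^{(p-1)\ell}\Mc_j\big(q,s+\tfrac1n\big)+n^CB^Ce^{C\ell}\Mc_j\big(q-1,s+\tfrac1n\big).$$
\end{lemma}

\begin{proof}
Set $\delta:=1/(2n)$. We use the intermediate functions
$$\widetilde\rho:=g_{j+\ell}+\varepsilon\psi_j\quad\text{and}\quad\widetilde\tau:=g_{j+\ell}+\varepsilon J_j.$$
By (P1) and (P4) we have $\rho_j\leq\widetilde\rho\leq\rho_{j+\ell}$. Let $U:=\{\widetilde\rho\leq s+\delta\}$. On $U$ we have $g_{j+\ell}\leq4$, hence $0\leq\tau_{j+\ell}\leq Cn$ by (P3). Apply Lemma \ref{lem:CLN} to the pair $(\widetilde\rho,\widetilde\tau)$ and to $u=\tau_{j+\ell}$. Since $\ddc\widetilde\tau\leq\ddc g_{j+\ell}+\ddc\tau_j$, we obtain
$$\Mc_{j+\ell}(q,s)\leq n^C\sum_{h=0}^qI_h,\quad\text{where}\quad I_h:=\int_U(\ddc g_{j+\ell})^h\wedge(\ddc\tau_j)^{q-h}\wedge\Omega_0^{k-q}.$$
Observe that $U\subset\{\rho_j\leq s+\delta\}$ and that $\{\rho_j\leq s+2\delta\}\subset\{g_j\leq4\}$.

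Suppose first that $h\leq p-1$. We apply Lemma \ref{lem:CLN} to $(\rho_j,\tau_j)$ and $u=g_{j+\ell}$. By (P2), we get
$$I_h\leq n^Cd_+^{h\ell}\Mc_j(q,s+2\delta)\leq n^Cd_+^{(p-1)\ell}\Mc_j(q,s+2\delta).$$

Suppose now that $h\geq p$. On $U$, properties (P1) and (P3) give $\ddc g_{j+\ell}\leq n^Ce^{C\ell}\Omega_j$, and we also have $e^{\psi_j}\leq e^{4/\varepsilon}\leq B^C$. So, by (P5),
$$I_h\leq n^CB^Ce^{C\ell}\int_U\Omega_j^{h-1}\wedge(\ddc\tau_j)^{q-h}\wedge\Omega_0^{k-q+1}.$$
We have $\Omega_j=\ddc u$ with $u:=\sum_{i=-n_-}^j\|z_i\|^2$, and $0\leq u\leq Cn$ on $\{g_j\leq4\}$. Lemma \ref{lem:CLN}, applied to $(\rho_j,\tau_j)$ and to this function, bounds the last integral by $n^C\Mc_j(q-1,s+2\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Since $\Omega\leq\Omega^-+\Omega^+$, on $\Ec^+$ we have $\lambda_{n_+,p}\leq1+\kappa_p\leq2B$. By (P4) this gives $\varepsilon\psi_{n_+}\leq1$, and by (P1) we get $\Ec^+\subset\{\rho_{n_+}\leq2\}$. As $\{\rho_{n_+}\leq3\}\subset V(3R)$, Lemma \ref{lem:CLN} yields
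$$\int_{\Ec^+}(\ddc u)^k\leq(kM)^k\Mc_{n_+}(k,3).$$

Let $\ell:=\lceil\sqrt{n\log n}\,\rceil$. Divide $[0,n_+]$ into $N:=\lceil n_+/\ell\rceil\leq n$ blocks of length at most $\ell$, and apply Lemma \ref{lem:step} to each of them, starting with the last one. The level $s$ stays in $[3,4]$. We obtain at most $2^N$ terms, and in each non-zero term the second alternative has been used at most $k$ times. Together with Lemma \ref{lem:base}, this gives
$$\Mc_{n_+}(k,3)\leq(2n^C)^N\,d_+^{(p-1)n_+}\,(Be^{\ell})^{Ck}\,n^Cd^{n_-}.$$
To conclude, note that $N\log n\leq2\sqrt{n\log n}$ and that $d_+^{(p-1)n_+}d^{n_-}=d^nd_+^{-n_+}$.
\end{proof}

\section{Quadratic forms and a closing lemma}

From now on $n$ is large, and we take $n_+:=\lfloor pn/k\rfloor$ and $n_-:=n-n_+$. By (F1),
\begin{equation}\label{eq:balance}
C^{-1}d^{n/k}\leq d_\pm^{n_\pm}\leq Cd^{n/k}.
\end{equation}
Set $\Phi:=f^{n_+}-f^{-n_-}$ and $H:=H_{n_-,n_+}$. By Lemma \ref{lem:Phi} and \eqref{eq:H}, we can fix $R\geq2$, independent of $n$, such that $\{\|\Phi\|\leq1\}\subset V(R-1)$ and $\B(R)$ contains the support of $\mu$. We also fix $\Lambda\geq1$, and use the set $\Ec$ of Section \ref{sec:metrics} with
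$$B:=8(n+1)\Lambda^2.$$

Let $L\geq3$ be a bound for the first two derivatives of $f^{\pm1}$ on $\B(R)$. If $\|\Phi(z)\|\leq1$, then $z_{n_+}$ and $z_{-n_-}$ lie in $\B(R)$, so $\|\Phi(z_{\pm1})\|\leq L\|\Phi(z)\|$. By induction, if $\|\Phi(z)\|\leq L^{-2n}$, then for $|i|\leq2n$ we have
\begin{equation}\label{eq:shift}
z_i\in V(R-1)\quad\text{and}\quad L^{-|i|}\|\Phi(z)\|\leq\|\Phi(z_i)\|\leq L^{|i|}\|\Phi(z)\|.
\end{equation}

We work with the two scales $r:=e^{-Kn}$ and $t:=r^2$. Here $K\geq\max(4\log L,\log d)$ is a large constant, depending only on $f$, which is chosen in the proof below. The constants $C$ in this section do not depend on $K$.

\begin{definition}
A point $z$ is \emph{good} if $\|\Phi(z)\|\leq t$ and $z_i\notin\Ec$ for all $|i|\leq n$. A fixed point $a$ of $f^n$ is a \emph{$\Lambda$-saddle} if $Df^n(a)$ has $p$ eigenvalues of modulus $>\Lambda$ and $k-p$ eigenvalues of modulus $<1/\Lambda$.
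\end{definition}

\begin{theorem}[Closing lemma]\label{thm:closing}
Let $z$ be a good point. Then $\Phi$ is injective on $\B(z,2r)$, and $\B(z,r)$ contains a fixed point $a(z)$ of $f^n$ which is a $\Lambda$-saddle.
\end{theorem}

The proof uses the indefinite Hermitian form
$$Q:=\sum_{j=0}^{n_+-1}(n_+-j)\,\omega_j-\sum_{j=1}^{n_-}(n_-+1-j)\,\omega_{-j}.$$
Since $f^*\omega_j=\omega_{j+1}$, comparing coefficients gives
\begin{equation}\label{eq:Q}
f^*Q-Q=\Omega-(n+1)\omega,\qquad Q\leq(n+1)\Omega^+-\Omega^-,\qquad f^*Q\geq\Omega^+-(n+1)\Omega^-.
\end{equation}

\begin{lemma}\label{lem:Q}
At every point of $V(R)\setminus\Ec$ we have $\Omega\geq\frac B4\omega$ and $f^*Q-Q\geq\omega$. Moreover, $Q$ is negative definite on a subspace of dimension $k-p$, and $f^*Q$ is positive definite on a subspace of dimension $p$.
\end{lemma}

\begin{proof}
We have $\kappa_p>B$ and $\kappa_{p+1}<1/B$. So there is a splitting $\C^k=E^u\oplus E^s$ with $\dim E^u=p$, orthogonal for both $\Omega^+$ and $\Omega^-$, such that $\Omega^+\geq B\Omega^-$ on $E^u$ and $\Omega^-\geq B\Omega^+$ on $E^s$. Write $v=v^u+v^s$. Since $\omega\leq\Omega^\pm\leq\Omega$, we get
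$$\|v\|^2\leq2\Omega^-(v^u)+2\Omega^+(v^s)\leq\frac2B\big(\Omega^+(v^u)+\Omega^-(v^s)\big)\leq\frac4B\Omega(v).$$
The other assertions follow from \eqref{eq:Q}, because $B\geq8(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
Let $|i|\leq n$ and $|j|\leq n$. By \eqref{eq:shift} and induction on $|j|$, the map $f^j$ sends $\B(z_i,L^{-n})$ into $\B(z_{i+j},1)\subset\B(R)$. Its first two derivatives are thus bounded by $e^{Cn}$ on this ball. In particular, $Q$ and $\Omega$ have $\Cc^1$ norm at most $e^{Cn}$ on $\B(z_i,L^{-n})$.

Let $Q_*$ be the value of $Q$ at $z_{-n_-}$. By Lemma \ref{lem:Q} at the points $z_{-n_-}$ and $z_{-n_--1}$, it has signature $(p,k-p)$. The same lemma gives, at the point $z$,
$$(f^{n_+})^*Q-(f^{-n_-})^*Q=\sum_{i=-n_-}^{n_+-1}(f^i)^*(f^*Q-Q)\geq\omega.$$
Recall that $\|z_{n_+}-z_{-n_-}\|\leq t$. Therefore, if $K$ is large enough, for all $y\in\B(z,2r)$ and $v\in\C^k$ we have
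\begin{equation}\label{eq:cone}
Q_*\big(Df^{n_+}(y)v\big)-Q_*\big(Df^{-n_-}(y)v\big)\geq(1-e^{Cn}r)\|v\|^2\geq\tfrac12\|v\|^2.
\end{equation}

The left-hand side of \eqref{eq:cone} is at most $e^{Cn}\|v\|\,\|D\Phi(y)v\|$. Hence $D\Phi(z)$ is invertible and $\|D\Phi(z)^{-1}\|\leq e^{Cn}$. For $K$ large, the map $y\mapsto y-D\Phi(z)^{-1}\Phi(y)$ is then $\frac12$-Lipschitz on $\B(z,2r)$, and it moves $z$ by at most $e^{Cn}t\leq r/2$. It follows that $\Phi$ is injective on $\B(z,2r)$ and has a zero $a\in\B(z,r)$. This point is fixed by $f^n$.

The matrix $F:=Df^{n_+}(a)\,Df^{-n_-}(a)^{-1}$ equals $Df^n(a_{-n_-})$, so it is conjugate to $Df^n(a)$. By \eqref{eq:cone}, we have $Q_*(Fv)>Q_*(v)$ for $v\neq0$. Thus $F$ has no eigenvalue of modulus one. If $v\neq0$ lies in the stable space of $F$, then $Q_*(v)<\lim Q_*(F^jv)=0$. Likewise, $Q_*$ is positive definite on the unstable space. These spaces therefore have dimensions $k-p$ and $p$.

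It remains to bound the eigenvalues. Let $Df^n(a)v=\lambda v$ with $v\neq0$, and set $\Lambda':=\max(|\lambda|,|\lambda|^{-1})$ and $v_i:=Df^i(a)v$. The sequence $|\lambda|^{-i/n}\|v_i\|$ is $n$-periodic, so it attains its maximum at some $0\leq i<n$. Then $\|v_{i+j}\|\leq\Lambda'\|v_i\|$ for $|j|\leq n$, and at the point $a_i$ we have $\Omega(v_i)\leq(n+1)\Lambda'^2\|v_i\|^2$. On the other hand, $\|a_i-z_i\|\leq L^nr$. So, for $K$ large, Lemma \ref{lem:Q} gives
$$\Omega\geq(B/4-1)\omega>(n+1)\Lambda^2\omega\quad\text{at }a_i.$$
Hence $\Lambda'>\Lambda$.
\end{proof}

\section{Periodic points}

Let $\Fix_n$ be the set of fixed points of $f^n$, and $\SPer_n(\Lambda)$ the set of $\Lambda$-saddles of least period $n$. We write $\SPer_n:=\SPer_n(1)$. For $k=2$, this is the set of all saddle points of least period $n$.

\begin{theorem}\label{thm:main}
Let $f$ be a regular automorphism of $\C^k$, and let $d$ and $\mu$ be as above. There are constants $A$ and $A_\beta$, for $0<\beta<2$, such that the following holds for all $n\geq1$.
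\begin{enumerate}
\item For every $\Lambda\geq1$,
$$0\leq d^n-\#\SPer_n(\Lambda)\leq A\Lambda^Ae^{A\sqrt{n\log n}}d^{n-n/k}.$$
\item Let $\SPer_n\subset P_n\subset\Fix_n$ and $\mu_n:=d^{-n}\sum_{a\in P_n}\delta_a$, where the points are counted with or without multiplicity. Then, for every $\Cc^2$ function $\phi$ on $\C^k$,
$$|\langle\mu_n-\mu,\phi\rangle|\leq Ad^{-n/k}\Big(n\|\phi\|_{\Cc^2}+e^{A\sqrt{n\log n}}\|\phi\|_\infty\Big).$$
\item For every $\Cc^\beta$ function $\phi$ on $\C^k$ with $0<\beta<2$,
$$|\langle\mu_n-\mu,\phi\rangle|\leq A_\beta\big(nd^{-n/k}\big)^{\beta/2}\|\phi\|_{\Cc^\beta}.$$
\end{enumerate}
\end{theorem}

We may assume that $n$ is large. We keep the notation of the previous section, and $K$ is now fixed. By Lemma \ref{lem:Phi}, the map $\Phi=(f^n-{\rm id})\circ f^{-n_-}$ is proper, and by (F4) its degree is $d^n$. For $\theta\in\C^k$, let $\nu_\theta$ be the sum of the Dirac masses at the $d^n$ points of $\Phi^{-1}(\theta)$, counted with multiplicity. Thus $\nu_0$ counts the points of $\Fix_n$ with their multiplicities. Let $\sigma$ be the uniform probability measure on the sphere $\{\|\theta\|=t\}$, and set
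$$u:=\log^+\frac{\|\Phi\|}{t},\qquad\nu:=(\ddc u)^k=\int\nu_\theta\,d\sigma(\theta).$$
The last equality holds because $\sigma=\big(\ddc\log^+(\|\theta\|/t)\big)^k$. We compare $\nu$ first with $d^n\mu$ and then with $\nu_0$.

\begin{lemma}\label{lem:smooth}
For every $\Cc^2$ function $\phi$, we have $|\langle\nu-d^n\mu,\phi\rangle|\leq Cn\,d^{n-n/k}\|\phi\|_{\Cc^2}$.
\end{lemma}

\begin{proof}
Both measures are supported by $\B(R)$. After multiplying $\phi$ by a fixed cut-off function, we may assume that it is supported by $\B(2R)$. Lemma \ref{lem:Phi} gives $|u-H|\leq\log(1/t)+C\leq Cn$. By Lemma \ref{lem:MA},
$$\langle\nu-d^n\mu,\phi\rangle=\sum_{j=0}^{k-1}\int(u-H)\,\ddc\phi\wedge(\ddc u)^j\wedge(\ddc H)^{k-1-j}.$$
The modulus of this sum is at most $Cn\|\phi\|_{\Cc^2}\int_{\B(2R)}\big(\ddc(u+H)\big)^{k-1}\wedge\omega$. By \eqref{eq:balance}, we have $0\leq u+H\leq Cd^{n/k}$ on $\B(3R)$. Lemma \ref{lem:CLN} with $\rho=\tau=\|z\|^2$ now bounds the last integral by $Cd^{n(k-1)/k}$.
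\end{proof}

\begin{lemma}\label{lem:bad}
The set of points that are not good has $\nu$-measure at most $\Lambda^Ce^{C\sqrt{n\log n}}d^{n-n/k}$.
\end{lemma}

\begin{proof}
Since $\nu$ is supported by $\{\|\Phi\|=t\}$, it suffices to obtain this bound for $\nu(f^{-i}(\Ec))$ for each $|i|\leq n$. Let $u_i:=u\circ f^{-i}$, so that $\nu(f^{-i}(\Ec))=\int_\Ec(\ddc u_i)^k$. The function $u_i$ may be very large on $V(3R)$, so we first modify it away from the support of this measure.

Set $c:=n\log L$, and recall that $t\leq L^{-8n}$. By \eqref{eq:shift}, we have $|u_i-u|\leq c$ on $\{u\leq5c\}$, and $(\ddc u_i)^k$ is supported by $\{u\leq c\}$. Define
$$\widetilde u:=\begin{cases}\max(u_i,2u-3c)&\text{on }\{u<5c\},\\ 2u-3c&\text{on }\{u>4c\}.\end{cases}$$
The two formulas agree on the overlap, so $\widetilde u$ is continuous, psh and non-negative on $\C^k$. It equals $u_i$ on $\{u<3c/2\}$, hence $(\ddc u_i)^k\leq(\ddc\widetilde u)^k$. On $V(3R)$ we have $\|\Phi\|\leq6R$, so $\widetilde u\leq2u+c\leq Cn$. The result follows from Proposition \ref{prop:key} applied to $\widetilde u$, together with \eqref{eq:balance}.
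\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\|\theta\|=t$. By Theorem \ref{thm:closing}, the good points of $\Phi^{-1}(\theta)$ have multiplicity one. Denote their number by $d^n-b(\theta)$. Lemma \ref{lem:bad} says that
\begin{equation}\label{eq:b}
\int b\,d\sigma\leq\Lambda^Ce^{C\sqrt{n\log n}}d^{n-n/k}.
\end{equation}
The map $z\mapsto a(z)$ is injective on these good points. Indeed, if $a(z)=a(z')$, then $z'\in\B(z,2r)$, and $\Phi$ is injective on this ball. So there are at least $d^n-b(\theta)$ distinct $\Lambda$-saddles. The number of points of $\Fix_n$ with least period less than $n$ is at most
$$\sum_{j\leq n/2}d^j\leq2d^{n/2}\leq2d^{n-n/k}.$$
Averaging over $\theta$ gives (1).

Now take $\Lambda=1$. Pairing each good point $z$ with $a(z)$, we get
$$|\langle\nu_0-\nu_\theta,\phi\rangle|\leq Crd^n\|\phi\|_{\Cc^1}+2b(\theta)\|\phi\|_\infty,$$
where $rd^n\leq1$ by the choice of $K$. We average over $\theta$ and use \eqref{eq:b} and Lemma \ref{lem:smooth}. This proves (2) for the measure $d^{-n}\nu_0$. In general, $\nu_0-d^n\mu_n$ is a positive measure of mass at most $d^n-\#\SPer_n$, and we conclude by (1).

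For (3), let $\eta:=(nd^{-n/k})^{1/2}<1$. Convolution with a radial kernel at scale $\eta$ gives a function $\phi_\eta$ such that
$$\|\phi_\eta\|_\infty\leq\|\phi\|_\infty,\qquad\|\phi-\phi_\eta\|_\infty\leq C\eta^\beta\|\phi\|_{\Cc^\beta},\qquad\|\phi_\eta\|_{\Cc^2}\leq C\eta^{\beta-2}\|\phi\|_{\Cc^\beta}.$$
Applying (2) to $\phi_\eta$, we find
$$|\langle\mu_n-\mu,\phi\rangle|\leq C\big(\eta^\beta+e^{A\sqrt{n\log n}}d^{-n/k}\big)\|\phi\|_{\Cc^\beta}.$$
Since $\beta<2$, the second term is bounded by $\eta^\beta$ times a constant depending only on $f$ and $\beta$.
\end{proof}

We finish with the lower bounds announced in the introduction. For a signed measure $m$, we denote by $\|m\|_{-\beta}$ the supremum of $|\langle m,\phi\rangle|$ over $\|\phi\|_{\Cc^\beta}\leq1$.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item For every H\'enon map of $\C^2$ of degree $d$,
$$\limsup_{n\to\infty}\Big\|\frac1{d^n}\sum_{a\in\SPer_n}\delta_a-\mu\Big\|_{-2}^{1/n}=d^{-1/2}.$$
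\item Let $k$ be even, $0<\beta\leq2$ and $\gamma>\beta/k$. There are a regular automorphism of $\C^k$ and a constant $c>0$ such that $\|m-\mu\|_{-\beta}\geq c\,d^{-\gamma n}$ for every $n\geq 1$ and every measure $m$ supported by at most $d^n$ points.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The upper bound is Theorem \ref{thm:main}(2). For large even $n$, Theorem \ref{thm:main}(1) gives $\#\SPer_{n/2}\geq\frac12d^{n/2}$. These points lie in $\Fix_n\setminus\SPer_n$, so $\#\SPer_n\leq d^n-\frac12d^{n/2}$. Testing against $\phi=1$ gives the lower bound.

(2) Let $f$ be the product of $k/2$ copies of the map $(x,y)\mapsto(x^D-y,x)$, where $D$ is a large integer. It is regular, with $d_\pm=D$. The compact set $Z:=\{G=0\}$ is invariant and contains the support of $\mu$.

Let $S$ be the largest modulus of a coordinate of a point of $Z$. Along an orbit of each factor we have $x_j^D=x_{j+1}+x_{j-1}$, so $S^{D-1}\leq2$. In the sup norm, it follows that the differentials of $f^{\pm1}$ are bounded by $2eD+1\leq7D$ on the $1/D$-neighborhood of $Z$. Thus, if $z$ is within distance $D^{-1}(7D)^{-j}$ of $Z$, then $z_{\pm j}$ lie in this neighborhood, and $G(z)\leq CD^{-j}$. Consequently
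$$G\leq C\,{\rm dist}(\cdot,Z)^\alpha\ \text{ near }Z,\qquad\text{where}\quad\alpha:=\frac{\log D}{\log(7D)}.$$
Since $\mu=(\ddc G)^k$, Lemma \ref{lem:CLN} with $\rho=\tau=\|z-w\|^2/\eta^2$ shows that $\mu(\B(w,\eta))\leq C_0\eta^{k\alpha}$ for all $w$ and $\eta>0$, with a constant $C_0\geq1$.

Choose $\eta$ such that $C_0d^n\eta^{k\alpha}=1/2$. There is a function $0\leq\phi\leq1$ with $\|\phi\|_{\Cc^\beta}\leq C\eta^{-\beta}$ that vanishes on the support of $m$ and equals $1$ outside its $\eta$-neighborhood. Then $\langle\mu-m,\phi\rangle\geq1/2$, so $\|m-\mu\|_{-\beta}\geq c\,d^{-\beta n/(k\alpha)}$. It suffices to take $D$ so large that $\beta/(k\alpha)\leq\gamma$.
\end{proof}

\begin{thebibliography}{DDK26}

\bibitem[BLS93]{BLS} E. Bedford, M. Lyubich and J. Smillie, Distribution of periodic points of polynomial diffeomorphisms of $\C^2$, \emph{Invent. Math.} 114 (1993).

\bibitem[B\l o00]{Blo} Z. B\l ocki, Equilibrium measure of a product subset of $\C^n$, \emph{Proc. Amer. Math. Soc.} 128 (2000).

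\bibitem[Bur12]{Bur} D. Burguet, Symbolic extensions in intermediate smoothness on surfaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012).

\bibitem[BCS22]{BCS} J. Buzzi, S. Crovisier and O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, \emph{Invent. Math.} 230 (2022).

\bibitem[Dem12]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DDK24]{DDK1} H. de Th\'elin, T.-C. Dinh and L. Kaufmann, Exponential equidistribution of periodic points for endomorphisms of $\P^k$, arXiv:2409.19787.

\bibitem[DDK26]{DDK2} H. de Th\'elin, T.-C. Dinh and L. Kaufmann, Quantitative dynamics of complex H\'enon maps, arXiv:2609.36105.

\bibitem[Din05]{Din} T.-C. Dinh, Decay of correlations for H\'enon maps, \emph{Acta Math.} 195 (2005).

\bibitem[DS16]{DS} T.-C. Dinh and N. Sibony, Equidistribution of saddle periodic points for H\'enon-type automorphisms of $\C^k$, \emph{Math. Ann.} 366 (2016).

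\bibitem[FRL06]{FRL} C. Favre and J. Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \emph{Math. Ann.} 335 (2006).

\bibitem[FM89]{FM} S. Friedland and J. Milnor, Dynamical properties of plane polynomial automorphisms, \emph{Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem[GV25]{GV} T. Gauthier and G. Vigny, Quantitative equidistribution of periodic points for rational maps, arXiv:2505.02608.

\bibitem[Gro03]{Gro} M. Gromov, On the entropy of holomorphic maps, \emph{Enseign. Math.} 49 (2003).

\bibitem[Lew80]{Lew} J. Lewowicz, Lyapunov functions and topological stability, \emph{J. Differential Equations} 38 (1980).

\bibitem[LZ25]{LZ1} M. Luo and Q. Zhou, Equidistribution of saddle periodic points for H\'enon-like maps, arXiv:2502.20103.

\bibitem[LZ26]{LZ2} M. Luo and Q. Zhou, Equidistribution of saddle periodic points for automorphisms on compact K\"ahler manifolds, arXiv:2609.30204.

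\bibitem[Oku26]{Oku} Y. Okuyama, Selberg and Brolin on value distribution of complex dynamics, arXiv:2602.08454.

\bibitem[Sib99]{Sib} N. Sibony, Dynamique des applications rationnelles de $\P^k$, in \emph{Dynamique et g\'eom\'etrie complexes}, Panor. Synth\`eses 8, Soc. Math. France, 1999.

\bibitem[Yom87]{Yom} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\end{thebibliography}

\end{document}
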